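# Power-saving Gowers uniformity of the Möbius function over $\mathbb F_q[t]$ in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\|\mu\|_{U^k}\ll_{q,k}q^{-c_kn}$ on the polynomials of degree less than $n$, for every finite field $\mathbb F_q$ and every $k$, with $c_k>0$ independent of $q$. In particular, the Möbius function has power-saving orthogonality to all polynomial phases, classical or not, of any fixed degree in any characteristic. Milićević and Ranđelović proved this orthogonality when the degree is smaller than the characteristic. We also obtain a power-saving error term for linear equations in primes of $\mathbb F_q[t]$. The proof lowers the order of the Gowers norm directly and uses no higher-order inverse theorem.

## 1. Introduction

Let $q$ be a power of a prime $p$. Let $G_n\subset\mathbb F_q[t]$ be the space of polynomials of degree less than $n$, and let $A_n=t^n+G_n$. We extend the Möbius function $\mu$ and the von Mangoldt function $\Lambda$ from monic polynomials so that they are invariant under $\mathbb F_q^\times$ and vanish at $0$.

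For a function $f$ on a coset $A$ of a finite abelian group $G$, put
$$\Delta_hf(x)=f(x)\overline{f(x+h)},\qquad \Delta_{\mathbf h}=\Delta_{h_1}\cdots\Delta_{h_k},\qquad \|f\|_{U^k(A)}^{2^k}=\mathbb E_{x\in A,\ \mathbf h\in G^k}\Delta_{\mathbf h}f(x).$$

### Previous results

Bienvenu and Lê [BL], and independently Porritt [Po], proved a power saving for the correlation of $\mu$ with linear phases. Bounds of the shape $q^{-n^c}$ were obtained in [BL] for quadratic phases with $p>2$, and by Meilin [Me] in higher degree under a condition on the characteristic. Meilin also deduced asymptotics for linear equations in primes under such a condition. The best result for general polynomial phases is that of Milićević and Ranđelović [MR]:
$$\big|\mathbb E_{x\in G_n}\mu(x)\chi(Q(x))\big|\ll p^{-\varepsilon_kn}\qquad\text{if }q=p\text{ and }\deg Q=k<p. \tag{1}$$
Here $\chi$ is a nontrivial additive character. They remark that their proof also works over non-prime fields.

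Bounds for Gowers norms are stronger than bounds for correlations, and the usual way to obtain them is through an inverse theorem. Polynomial inverse theorems are known for $U^3$, by Gowers, Green, Manners and Tao [GGMT], and for $U^4$, by Green and Peluse [GP]. With (1), they give a power saving for $\|\mu\|_{U^k}$ when $k\le\min(4,p)$. For $5\le k\le p$, Milićević's quasipolynomial inverse theorem [Mi] gives $\|\mu\|_{U^k}\ll p^{-n^c}$.

By geometric methods, Sawin and Shusterman [SS] proved power savings in the Chowla and twin prime conjectures. They need $q$ to be a sufficiently large power of an odd prime, in terms of the number of shifts.

### New results

Put $c_k=2^{-2^{Ck}}$, where $C$ is a sufficiently large absolute constant. All the following results hold for every prime power $q$.

**Theorem A.** For every $k\ge2$,
$$\|\mu\|_{U^k(G_n)}+\|\mu\|_{U^k(A_n)}\ll_{q,k}q^{-c_kn}.$$

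A map $Q:G_n\to\mathbb R/\mathbb Z$ is a possibly non-classical polynomial of degree at most $k$ if any $k+1$ additive derivatives annihilate it. This includes the phases of all polynomials of degree at most $k$ over $\mathbb F_q$ or $\mathbb F_p$. For such $Q$ we have $|\mathbb E\,\mu e^{2\pi iQ}|\le\|\mu e^{2\pi iQ}\|_{U^{k+1}}=\|\mu\|_{U^{k+1}}$. So Theorem A removes the hypothesis $k<p$ from (1).

**Corollary B.** For every $k\ge1$ and every possibly non-classical polynomial $Q$ of degree at most $k$,
$$\big|\mathbb E_{x\in G_n}\mu(x)e^{2\pi iQ(x)}\big|\ll_{q,k}q^{-c_{k+1}n}.$$

The next result is the analogue of the Green–Tao–Ziegler theorem [GT, GTZ], with a power-saving error. The letter $P$ denotes a monic irreducible polynomial, and $|P|=q^{\deg P}$.

**Theorem C.** Let $s\ge2$. Let $L_1,\dots,L_s$ be affine-linear forms in $d$ variables over $\mathbb F_q[t]$, with constant terms in $G_n$, whose linear parts are pairwise linearly independent over $\mathbb F_q(t)$. Then
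$$\mathbb E_{\mathbf x\in G_n^d}\prod_{i=1}^s\mu(L_i(\mathbf x))=O(q^{-c_sn}),\qquad \mathbb E_{\mathbf x\in G_n^d}\prod_{i=1}^s\Lambda(L_i(\mathbf x))=\prod_P\beta_P+O(q^{-c_sn}),$$
where
$$\beta_P=(1-|P|^{-1})^{-s}\,\mathbb E_{\mathbf x\bmod P}\prod_i1_{P\nmid L_i(\mathbf x)}.$$
The implied constants depend only on $q$ and the linear parts.

We also obtain a function field analogue, with polynomial bounds, of a theorem of Frantzikinakis and Host [FH].

**Theorem D.** If $f$ is a multiplicative function on monic polynomials with $|f|\le1$, then for $k\ge2$ and $n\ge1$,
$$\|f\|_{U^k(A_n)}\ll_{q,k}\big(\|f\|_{U^2(A_n)}+1/n\big)^{c_k}.$$

Theorem A is sharp apart from the value of $c_k$. Indeed, the term $h=0$ in $\|\mu\|_{U^k}^{2^k}=\mathbb E_h\|\Delta_h\mu\|_{U^{k-1}}^{2^{k-1}}$ gives $\|\mu\|_{U^k}\gg q^{-n/2^k}$.

### Method

Suppose that $f$ has large $U^{r+2}$ norm. As in Gowers's work [Go], $\Delta_{\mathbf h}f$ has a large Fourier coefficient at a frequency $\phi(\mathbf h)$ for many $\mathbf h\in G_n^r$, and $\phi$ may be taken to be a Freiman homomorphism in each variable.

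We do not classify $\phi$. If $f$ is built from Dirichlet convolutions, then $\phi$ satisfies a dilation relation for many polynomials $a$. We find among these $a$ a cube of bounded dimension on which the relation has very few low-degree solutions. This forces $\phi$, on a dense set, to be a sum of functions that each omit a variable. It follows that $f$ has large $U^{r+1}$ norm.

This last step comes from the degree-lowering method of Peluse and Prendiville [PP]. The use of Vaughan's identity and of blocks of coefficients follows [BL, MR]. Lemma 3 builds on the idea that the reciprocal of a generic affine form has full degree on the Boolean cube, which is familiar in proof complexity [FSTW, BLRS].

Besides basic properties of Gowers norms [TV], we use the following known results.

* **Linear phases** [BL, §4]. For every additive character $\chi$ of $\mathbb F_q$ and every linear form $\xi$ on $G_n$,
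$$\big|\mathbb E_{x\in A_n}\mu(x)\chi(\xi(x-t^n))\big|\ll_q q^{-n/5}. \tag{2}$$
* **Balog–Szemerédi–Gowers and Plünnecke–Ruzsa** [TV]. Suppose that a finite subset $\Gamma$ of an abelian group has at least $\kappa|\Gamma|^3$ additive quadruples, where $0<\kappa\le1/2$. Then some $\Gamma'\subseteq\Gamma$ satisfies $|\Gamma'|\ge\kappa^{O(1)}|\Gamma|$ and $|l\Gamma'-l'\Gamma'|\le\kappa^{-O(l+l')}|\Gamma'|$ for all $l,l'\ge1$.
* **Elementary estimates.** A nonzero polynomial of degree at most $n$ has $q^{o(n)}$ divisors. For $n\ge1$ we have $\sum_{x\in A_n}\Lambda(x)=q^n$ and $\prod_{\deg P\le n}(1-|P|^{-1})^{-1}\asymp n$.

## 2. Notation and two standard lemmas

Fix $r\ge1$ and set
$$J=r2^{r+3},\qquad g=2(J+1),\qquad R=(g+1)(r+2),\qquad \mathcal Q=\{0,1\}^R,\qquad M=2^R+1.$$
A constant $K\ge1$ is *admissible* if it depends only on $r$ and is at most $2^{2^{O(r)}}$. In Sections 2–4 all implied constants are absolute.

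Write $G=G_n$, and let $G^*$ be its dual as an $\mathbb F_q$-vector space. Fix a nontrivial additive character $\chi$ of $\mathbb F_q$. For $\xi\in G^*$ and $f:A_n\to\mathbb C$, put
$$\chi_\xi(x)=\chi(\xi(x-t^n)),\qquad \widehat f(\xi)=\mathbb E_{x\in A_n}f(x)\chi_\xi(x).$$
For $a\in A_m$ and $Y=G_{n-m}$, define $a^*:G^*\to Y^*$ by $(a^*\xi)(y)=\xi(ay)$. As a function of $y\in A_{n-m}$, $\chi_\xi(ay)$ is a unimodular constant times $\chi_{a^*\xi}(y)$.

We use the box form of the Cauchy–Schwarz inequality. Let $F,b_1,\dots,b_r$ be functions on a product of $r$ finite sets, where $|b_j|\le1$ and $b_j$ does not depend on the $j$th variable. With $\mathcal C$ denoting complex conjugation,
$$\Big|\mathbb E_{\mathbf v}F(\mathbf v)\prod_jb_j(\mathbf v)\Big|^{2^r}\le\mathbb E_{\mathbf v^0,\mathbf v^1}\prod_{\epsilon\in\{0,1\}^r}\mathcal C^{|\epsilon|}F(v_1^{\epsilon_1},\dots,v_r^{\epsilon_r}). \tag{3}$$

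A *line* in a product of $r$ sets is obtained by fixing all coordinates but one. A *Freiman $M$-homomorphism* is a map that preserves all relations $x_1+\dots+x_l=x_1'+\dots+x_l'$ with $l\le M$.

**Lemma 1.** Let $f:A_n\to\mathbb C$ satisfy $|f|\le1$ and $\|f\|_{U^{r+2}}\ge\delta>0$. Put $\eta=\delta^{2^{r+2}}/2$. There are a map $\phi:G^r\to G^*$ and a set $E\subseteq G^r$ of density at least $(\delta/q)^{K_0}$, with $K_0$ admissible, such that:

1. $|\widehat{\Delta_{\mathbf h}f}(\phi(\mathbf h))|\ge\eta$ for all $\mathbf h\in E$;
2. $\phi$ is a Freiman $M$-homomorphism on the intersection of $E$ with each line.

*Proof.* Let $\phi(\mathbf h)$ maximise $|\widehat{\Delta_{\mathbf h}f}|$. We have $\|f\|_{U^{r+2}}^{2^{r+2}}=\mathbb E_{\mathbf h}\sum_\xi|\widehat{\Delta_{\mathbf h}f}(\xi)|^4$. By Parseval, property 1 therefore holds on a set of density at least $\eta$.

We refine this set using the following claim. *Suppose that $|F|\le1$ and $|\widehat{\Delta_hF}(\varphi(h))|\ge\eta$ for all $h$ in a set $B\subseteq G$ of density at least $\sigma$. Then $\varphi$ is a Freiman $M$-homomorphism on a subset of $B$ of density at least $(\sigma\eta/q)^{O(M)}$ in $G$.*

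To prove the claim, choose unimodular $c(h)$ such that
$$\sigma\eta\le\mathbb E_{x,x'}F(x)\overline{F(x')}\,1_B(x'-x)c(x'-x)\chi_{\varphi(x'-x)}(x).$$
Apply (3) in $x,x'$ to remove the two copies of $F$. Then translate the four resulting variables $x_0,x_1,x_0',x_1'$ by a common element of $G$ and average over it. Writing $h_{ij}=x_j'-x_i$, the only surviving terms have all $h_{ij}\in B$ and
$$\varphi(h_{00})+\varphi(h_{11})=\varphi(h_{01})+\varphi(h_{10}).$$
Thus the graph $\Gamma$ of $\varphi|_B$ has at least $(\sigma\eta)^4|G|^3$ additive quadruples.

Take $\Gamma'$ from the Balog–Szemerédi–Gowers theorem and let $\Sigma=\{\xi:(0,\xi)\in M\Gamma'-M\Gamma'\}$. Since $\Gamma'$ is a graph, $|\Sigma||\Gamma'|\le|(M+1)\Gamma'-M\Gamma'|$. Hence $|\Sigma|\le(2/\sigma\eta)^{O(M)}$.

Choose $l$ with $|\Sigma|<q^l\le q|\Sigma|$. With positive probability, a random linear map $\pi:G^*\to\mathbb F_q^l$ kills no nonzero element of $\Sigma$. For such a $\pi$, restrict $\Gamma'$ to the largest fibre of $\pi\circ\varphi$. This proves the claim.

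Now treat the $r$ directions in turn. If the current set has density $\sigma$, it has density at least $\sigma/2$ on at least a proportion $\sigma/2$ of the lines in direction $j$. Apply the claim on these lines, with $F$ the derivative of $f$ in the other $r-1$ variables, and discard the other lines. The final density is at least $(\eta/q)^{O(M)^r}$. ∎

Let $V$ be a subset of a product of $r$ finite sets. A map from $V$ to an $\mathbb F_q$-vector space is *degenerate* if it is the restriction of a sum $F_1+\dots+F_r$ in which $F_j$ does not depend on the $j$th variable.

**Lemma 2.** Let $f,\eta,\phi,E$ be as in Lemma 1. Let $Z\le G$ be a subspace, let $V\subseteq Z^r$ have density $\tau$, and suppose that $\mathbf b+V\subseteq E$. If $\mathbf z\mapsto\phi(\mathbf b+\mathbf z)|_Z\in Z^*$ is degenerate on $V$, then
$$\|f\|_{U^{r+1}}^2\ge\eta^2\tau\,[G:Z]^{-r-1}.$$

*Proof.* Lift the $r$ summands from $Z^*$ to $G^*$. Their sum differs from $\phi$ by a function with values in $Z^\perp$, which has $[G:Z]$ elements. Restrict to the most common value and absorb it into one summand. We obtain maps $\phi_j:G^r\to G^*$, with $\phi_j$ independent of $h_j$, such that $\phi=\sum_j\phi_j$ on a subset of $E$ of density at least $\tau[G:Z]^{-r-1}$ in $G^r$. Hence
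$$\eta^2\tau[G:Z]^{-r-1}\le\mathbb E_{\mathbf h}\Big|\widehat{\Delta_{\mathbf h}f}\Big(\sum_j\phi_j(\mathbf h)\Big)\Big|^2=\mathbb E_{x,u}\mathbb E_{\mathbf h}\Delta_{\mathbf h}\Delta_uf(x)\prod_j\chi\big(-\phi_j(\mathbf h)(u)\big).$$
Fix $x,u$ and expand $\Delta_{\mathbf h}$. Every factor omits some $h_j$, except the value of $\Delta_uf$ at $x+h_1+\dots+h_r$. By (3) and Hölder's inequality, the right side is at most $\mathbb E_u\|\Delta_uf\|_{U^r}\le\|f\|_{U^{r+1}}^2$. ∎

## 3. Rigid cubes

Every map $\Xi$ from a cube $\{0,1\}^l$ to an abelian group has a unique expansion
$$\Xi(\omega)=\sum_{I\subseteq[l]}\omega^I\xi_I,\qquad \omega^I=\prod_{i\in I}\omega_i.$$
Each $\xi_I$ is a fixed integer combination of the values of $\Xi$. We say that $\Xi$ has *degree at most $r$* if $\xi_I=0$ whenever $|I|>r$.

The first lemma lets us extend low-degree maps on a cube to polynomials in one variable $X$, compatibly with multiplication by $X$.

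**Lemma 3.** Let $e\ge1$. For $\mathbf u\in G_e^{r+2}$ and $\omega\in\{0,1\}^{r+2}$, write $x_\omega=\sum_i\omega_iu_i$. For all but a proportion at most $2^{2r+5}q^{-e}$ of the tuples $\mathbf u$, there are a nonzero $\Theta\in\mathbb F_q[t]$ and polynomials $\ell_\omega\in\mathbb F_q[t][X]$ such that:

1. $\deg_X\ell_\omega\le2^{r+3}$ and $\deg_t\ell_\omega\le2^{2r+6}e$;
2. $\sum_\omega\ell_\omega=\Theta$, and $\ell_\omega(x_\nu)=\Theta1_{\omega=\nu}$ for all $\omega,\nu$;
3. $\sum_\omega\omega^I(X-x_\omega)\ell_\omega(X)=0$ whenever $|I|\le r$.

We call such tuples *good*.

*Proof.* Put $N=2^{r+1}$ and $u=u_{r+2}$. For $\nu\in\{0,1\}^{r+1}$, abbreviate $x_{(\nu,0)}$ to $x_\nu$, and define
$$\Pi(X)=\prod_\nu(X-x_\nu),\qquad \rho(X)=\sum_\nu(-1)^{|\nu|}\frac{\Pi(X)}{X-x_\nu}.$$
The $x_\nu$ are distinct except with probability at most $N^2q^{-e}$. When they are distinct, $\rho(x_\nu)\ne0$ for all $\nu$, so $\rho$ is nonzero and coprime to $\Pi$ over $\mathbb F_q(t)$.

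We also require that $u$ is not a difference of two, possibly equal, roots of $\Pi\rho$. Given $u_1,\dots,u_{r+1}$, this excludes at most $4N^2$ values of $u$. The total excluded proportion is at most $5N^2q^{-e}\le2^{2r+5}q^{-e}$.

Under these conditions the polynomials
$$F_0=\rho(X)\Pi(X-u),\qquad F_1=\rho(X-u)\Pi(X)$$
are coprime over $\mathbb F_q(t)$. They have $X$-degree less than $2N$ and $t$-degree at most $2Ne$. Let $\Theta\ne0$ be their resultant in $X$. Cramer's rule for the Sylvester matrix gives $B_0F_0+B_1F_1=\Theta$, where $B_i\in\mathbb F_q[t][X]$, $\deg_XB_i<2N$ and $\deg_tB_i\le8N^2e$. For $\omega=(\nu,\epsilon)$, put
$$\ell_\omega(X)=(-1)^{|\nu|}B_\epsilon(X)\frac{\Pi(X)\Pi(X-u)}{X-x_\omega}.$$

The degree bounds in property 1 follow, and $\sum_\omega\ell_\omega=B_0F_0+B_1F_1=\Theta$. The polynomial $\ell_\omega$ vanishes at $x_{\omega'}$ for every $\omega'\ne\omega$, which gives the rest of property 2. Property 3 holds because $\sum_\nu(-1)^{|\nu|}(\nu,\epsilon)^I=0$ for each $\epsilon$ when $|I|\le r$. ∎

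The next lemma is related to the exactness of the Buchsbaum–Rim complex. We give a direct proof.

**Lemma 4.** Let $\mathbb F$ be a field and let $s\ge J$. Suppose that $F_0,\dots,F_{g+s}\in\mathbb F[X_0,\dots,X_g]$ have degree at most $J$ and satisfy
$$\sum_{i=0}^gX_iF_{l+i}=0\qquad(0\le l\le s).$$
Then every $F_l$ is zero.

*Proof.* We may assume that $\mathbb F$ is algebraically closed. For $h(T)=\sum_{i=0}^gx_iT^i$, define a linear functional on polynomials of degree at most $g+s$ by $\mathcal E_h(T^l)=F_l(x_0,\dots,x_g)$. The hypothesis says that $\mathcal E_h(T^lh)=0$ for $0\le l\le s$.

Fix $b(T)$ of degree $g-1$ and take $h=(T-\lambda)b$. Then
$$\mathcal E_h(T^{J+1}b)=\lambda^{J+1}\mathcal E_h(b).$$
Both $\mathcal E_h(T^{J+1}b)$ and $\mathcal E_h(b)$ are polynomials in $\lambda$ of degree at most $J$. So $\mathcal E_h(b)=0$ for every $\lambda$.

If $h$ has $g$ distinct roots $\lambda$, the polynomials $h/(T-\lambda)$ span the polynomials of degree less than $g$. Thus $F_0,\dots,F_{g-1}$ vanish on a Zariski dense set, and so they are zero. The recurrence shows that the remaining $F_l$ are zero as well. ∎

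**Proposition 5.** There is an admissible $K_1$ with the following property. Let $0<\sigma\le1$, $m\le n/2$ and $q^m\ge(q/\sigma)^{K_1}$. Put $Y=G_{n-m}$. Let $(\Omega_a)_{a\in A_m}$ be subsets of a finite set, with average density at least $\sigma$.

Then there are a map $\omega\mapsto a_\omega\in A_m$ of degree at most $1$ on $\mathcal Q$, and a subspace $Z\le G$ of index at most $(q/\sigma)^{K_1}$, such that the following hold.

(i) The set $\bigcap_\omega\Omega_{a_\omega}$ has density at least $\sigma^{2^R}/2$.

(ii) If $\Xi:\mathcal Q\to G^*$ has degree at most $r$ and $a_\omega^*\Xi(\omega)$ is independent of $\omega$, then $\Xi(\omega)\in Z^\perp$ for all $\omega$.

(iii) There are linear maps $\lambda_{\nu,\omega}:Z\to Y$, for $\nu,\omega\in\mathcal Q$, such that
$$\sum_{\omega\in\mathcal Q}\omega^Ia_\omega\lambda_{\nu,\omega}(z)=\nu^Iz\qquad(z\in Z,\ \nu\in\mathcal Q,\ |I|\le r).$$

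*Proof.* **Choice of the cube.** Let $e$ be the least integer with $q^e\ge2^{2r+6}(g+1)\sigma^{-2^R}$. Then $q^e\le(q/\sigma)^{2^{O(R)}}$. Taking $K_1=2^{O(R)}$ large enough ensures that $m\ge e+g$. Put $d=\lfloor(m-e)/g\rfloor\ge1$.

Choose $a_0\in A_m$ and $\mathbf u_0,\dots,\mathbf u_g\in G_e^{r+2}$ independently and uniformly. Write $\omega\in\mathcal Q$ in blocks $\omega_0,\dots,\omega_g\in\{0,1\}^{r+2}$, and set
$$x_{i,\omega_i}=\omega_i\cdot\mathbf u_i,\qquad a_\omega=a_0+\sum_{i=0}^gt^{id}x_{i,\omega_i}.$$
Since $gd+e\le m$, every $a_\omega$ lies in $A_m$.

For $S\subseteq A_m$ and a subgroup $H\le G_m$, the Cauchy–Schwarz inequality gives $\mathbb E_{u\in H}\operatorname{dens}(S\cap(S-u))\ge\operatorname{dens}(S)^2$. Iterating with Jensen's inequality, all the $a_\omega$ lie in $S$ with probability at least $\operatorname{dens}(S)^{2^R}$. Apply this to $S=\{a:v\in\Omega_a\}$ and average over $v$. The expected density of $\bigcap_\omega\Omega_{a_\omega}$ is then at least $\sigma^{2^R}$.

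The probability that some $\mathbf u_i$ is not good is at most $\sigma^{2^R}/2$. We can therefore fix a choice for which (i) holds and all the $\mathbf u_i$ are good.

Let $\ell_{i,\omega_i}$ and $\Theta_i$ be given by Lemma 3 for $\mathbf u_i$. Put
$$\ell_\omega(\mathbf X)=\prod_{i=0}^g\ell_{i,\omega_i}(X_i),\qquad \Theta=\prod_{i=0}^g\Theta_i,\qquad L=(g+1)2^{2r+6}e.$$
Then $\sum_\omega\ell_\omega=\Theta$ and $\deg_t\ell_\omega\le L$. If $L>n/4$, take $Z=0$. Its index is at most $q^{4L}\le(q/\sigma)^{K_1}$, and (ii) and (iii) are trivial. From now on assume that $L\le n/4$.

**Proof of (ii).** Identify $\xi\in G^*$ with the polynomial $\sum_{j<n}\xi(t^j)t^{n-1-j}$. Then $\xi(z)$ is the coefficient of $t^{n-1}$ in $z\xi$. So $a^*\xi$ records the coefficients of $a\xi$ at the exponents in $[m,n)$.

Let $\mathcal W$ be the vector space of maps $\Xi$ that satisfy the hypothesis of (ii).

*Claim.* If $\Xi\in\mathcal W$ and every $\Xi(\omega)$ is supported on exponents in $[m+L-gd,\ n-L)$, then $\Xi=0$.

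To prove the claim, define
$$\widetilde\Xi(\mathbf X)=\sum_\omega\ell_\omega(\mathbf X)\Xi(\omega)\in\mathbb F_q[t][X_0,\dots,X_g].$$
Its $t$-exponents lie in $[m+L-gd,\ n)$. Its value at $(x_{i,\omega_i})_i$ is $\Theta\,\Xi(\omega)$, so it suffices to show that $\widetilde\Xi=0$.

For $|I|\le r$, the sum $\sum_\omega\omega^I\ell_\omega$ factors over the $g+1$ blocks. A block disjoint from $I$ contributes $\Theta_i$, which does not involve $\mathbf X$. Hence $\widetilde\Xi$ has total degree at most $r2^{r+3}=J$ in $\mathbf X$.

The same factorisation and Lemma 3(3) give $\sum_\omega(X_i-x_{i,\omega_i})\ell_\omega\Xi(\omega)=0$ for each $i$. Consequently
$$\Big(a_0+\sum_it^{id}X_i\Big)\widetilde\Xi-\Theta a_0\Xi(0)=\sum_\omega\ell_\omega\cdot\big(a_\omega\Xi(\omega)-a_0\Xi(0)\big). \tag{4}$$
Since $\Xi\in\mathcal W$, the brackets on the right have no $t$-exponents in $[m,n)$. So (4) has no $t$-exponents in $[m+L,n)$.

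Suppose that $\widetilde\Xi\ne0$. Let $\sum_jF_j(\mathbf X)t^j$ be its homogeneous part of highest degree in $\mathbf X$. The part of (4) of the next higher degree gives
$$\sum_{i=0}^gX_iF_{j-id}=0\qquad(m+L\le j<n).$$
We have $n-m-L\ge n/4\ge(J+1)d$, because $d\le n/(2g)$. Thus each residue class modulo $d$ supplies at least $J+1$ consecutive equations. Apply Lemma 4 to each class, with the order of the variables reversed. It gives $F_j=0$ for all $j\in[m+L-gd,\ n)$. These are all the possible exponents, so we have a contradiction. This proves the claim.

The support condition in the claim consists of at most $2^R(m-gd+2L)$ linear conditions, and $m-gd<e+g$. Therefore $\dim\mathcal W\le2^R(e+g+2L)$. Let $Z$ be the common kernel of all $\Xi(\omega)$ with $\Xi\in\mathcal W$ and $\omega\in\mathcal Q$. Then (ii) holds, and
$$\operatorname{codim}Z\le4^R(e+g+2L)\le2^{O(R)}e.$$
This gives the required index bound, with $K_1=2^{O(R)}$ admissible.

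**Proof of (iii).** Consider the linear map on $Y^{\mathcal Q}$ given by
$$(y_\omega)_\omega\longmapsto\Big(\sum_\omega\omega^Ia_\omega y_\omega\Big)_{|I|\le r}.$$
Suppose that a tuple $(\xi_I)_{|I|\le r}$ of elements of $G^*$ annihilates its image. Then $\Xi(\omega)=\sum_I\omega^I\xi_I$ satisfies $a_\omega^*\Xi(\omega)=0$ for all $\omega$. By (ii), $\sum_I\xi_I(\nu^Iz)=\Xi(\nu)(z)=0$ for all $z\in Z$ and $\nu\in\mathcal Q$. Hence $(\nu^Iz)_I$ lies in the image. For each $\nu$, choose preimages that depend linearly on $z$. ∎

## 4. Degree lowering

**Proposition 6.** There is an admissible $K$ with the following property. Let $f:A_n\to\mathbb C$ satisfy $|f|\le1$ and $\|f\|_{U^{r+2}}\ge\delta>0$. Then there is $D:A_n\to\mathbb C$ with
$$|D|\le1,\qquad |\mathbb E_xf(x)D(x)|\ge(\delta/q)^K,$$
for which the following implication holds.

Let $m\le n/2$, let $\beta:A_{n-m}\to\mathbb C$ satisfy $|\beta|\le1$, and suppose that
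$$\mathbb E_{a\in A_m}\big|\mathbb E_{y\in A_{n-m}}\beta(y)D(ay)\big|\ge\gamma>0. \tag{5}$$
If either $\beta\equiv1$ or $q^m\ge(q/\gamma)^K$, then $\|f\|_{U^{r+1}}\ge(\gamma\delta/q)^K$.

*Proof.* Take $\eta,E,\phi$ from Lemma 1 and define
$$D(x)=\mathbb E_{\mathbf h\in G^r}c(\mathbf h)\chi_{\phi(\mathbf h)}(x)\prod_{\epsilon\in\{0,1\}^r\setminus\{0\}}\mathcal C^{|\epsilon|}f(x+\epsilon\cdot\mathbf h).$$
Here $c$ vanishes off $E$. On $E$ it is unimodular and makes $c(\mathbf h)\widehat{\Delta_{\mathbf h}f}(\phi(\mathbf h))$ positive. Then $|D|\le1$ and $\mathbb E fD\ge\eta(\delta/q)^{K_0}$.

Assume (5), and put $Y=G_{n-m}$.

**Step 1: a dilation relation.** Fix $a\in A_m$ and insert the definition of $D$ into $S_a=\mathbb E_y\beta(y)D(ay)$. For $\mathbf v\in Y^r$, replace $y$ by $y+\sum_jv_j$ and $\mathbf h$ by $\mathbf h-a\mathbf v$. Then average over $\mathbf v$.

The argument of the copy of $f$ indexed by $\epsilon$ becomes
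$$ay+\epsilon\cdot\mathbf h+\sum_j(1-\epsilon_j)av_j.$$
It omits some $v_j$, since $\epsilon\ne0$. The product of the remaining factors is
$$\beta\Big(y+\sum_jv_j\Big)\,c'(\mathbf h,\mathbf v)\,\chi_{a^*\phi(\mathbf h-a\mathbf v)}(y),$$
where $c'$ does not depend on $y$ and $|c'(\mathbf h,\mathbf v)|=1_E(\mathbf h-a\mathbf v)$.

Apply Hölder's inequality in $(y,\mathbf h)$ and (3) in $\mathbf v$. Put $\mathbf w=\mathbf v^1-\mathbf v^0$, rename $\mathbf h-a\mathbf v^0$ as $\mathbf h$, and perform the average over $y$. We get
$$|S_a|^{2^r}\le\mathbb E_{\mathbf h\in G^r,\ \mathbf w\in Y^r}1_E(\mathbf h)\big|\widehat{\Delta_{\mathbf w}\beta}(\theta_a(\mathbf h,\mathbf w))\big|,$$
where
$$\theta_a(\mathbf h,\mathbf w)=\sum_{\epsilon\in\{0,1\}^r}(-1)^{|\epsilon|}a^*\phi(h_1-\epsilon_1aw_1,\dots,h_r-\epsilon_raw_r). \tag{6}$$

Let $\pi_{\mathbf w}(\theta)$ be the probability over $a$ and $\mathbf h$ that $\mathbf h\in E$ and $\theta_a(\mathbf h,\mathbf w)=\theta$. By (5), the Cauchy–Schwarz inequality and Parseval,
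$$\gamma^{2^r}\le\mathbb E_{\mathbf w}\sum_\theta\pi_{\mathbf w}(\theta)\big|\widehat{\Delta_{\mathbf w}\beta}(\theta)\big|\le\Big(\mathbb E_{\mathbf w}\max_\theta\pi_{\mathbf w}(\theta)\Big)^{1/2}.$$
Put $\sigma=\gamma^{2^{r+1}}$. There is therefore a map $\psi:Y^r\to Y^*$, independent of $a$, such that the sets
$$\Omega_a=\{(\mathbf h,\mathbf w)\in E\times Y^r:\theta_a(\mathbf h,\mathbf w)=\psi(\mathbf w)\}$$
have average density at least $\sigma$ in $G^r\times Y^r$. If $\beta\equiv1$, the first inequality shows that we may take $\psi=0$.

**Step 2: small $m$.** Suppose that $q^m<(q/\sigma)^{K_1}$. Provided $K\ge2^{r+1}K_1$, the hypothesis forces $\beta\equiv1$, so we take $\psi=0$.

By averaging, there are $a$ and $\mathbf b\in G^r$ such that $(\mathbf b+a\mathbf w,\mathbf w)\in\Omega_a$ for at least a proportion $\sigma$ of all $\mathbf w\in Y^r$. When $\mathbf h=\mathbf b+a\mathbf w$, every term of (6) with $\epsilon\ne0$ omits some $w_j$. So $a^*\phi(\mathbf b+a\mathbf w)$ is degenerate on this set of $\mathbf w$. Lemma 2 with $Z=aY$ gives
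$$\|f\|_{U^{r+1}}^2\ge\eta^2\sigma q^{-m(r+1)}\ge\eta^2\sigma(\sigma/q)^{(r+1)K_1},$$
which suffices.

We may now assume that $q^m\ge(q/\sigma)^{K_1}$. Take $a_\omega$, $Z$ and $\lambda_{\nu,\omega}$ from Proposition 5. Regard $\Omega=\bigcap_\omega\Omega_{a_\omega}$ as a subset of $(G\times Y)^r$.

**Step 3: a grid inside $\Omega$.** Let $\mathcal L$ be the set of the maps $\lambda_{\nu,\omega}$. Introduce the set of labels $\mathcal S=(\mathcal Q\times\mathcal L)\cup\{*\}$, so that $|\mathcal S|\le8^R+1$. To each label attach a linear map $T_s:Z\to G$, namely
$$T_{(\omega,\lambda)}z=a_\omega\lambda(z),\qquad T_*z=z.$$

For $1\le j\le r$, choose independent uniform elements $b_{j,s}\in G$ for $s\in\mathcal S$, and $y_{j,\lambda}\in Y$ for $\lambda\in\mathcal L\cup\{*\}$. For $z\in Z$, define points of $G\times Y$ by
$$p_{j,(\omega,\lambda)}(z)=\big(b_{j,(\omega,\lambda)}+a_\omega\lambda(z),\ y_{j,\lambda}+\lambda(z)\big),\qquad p_{j,*}(z)=(b_{j,*}+z,\ y_{j,*}).$$
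The second coordinate does not depend on $\omega$. Let $V$ be the set of $\mathbf z\in Z^r$ such that
$$\big(p_{1,s_1}(z_1),\dots,p_{r,s_r}(z_r)\big)\in\Omega\qquad\text{for all }s_1,\dots,s_r\in\mathcal S.$$

Fix $j$, $z$ and a set $B\subseteq G\times Y$, and write $B_y=\{h:(h,y)\in B\}$. The probability that $p_{j,s}(z)\in B$ for all $s$ is
$$\operatorname{dens}(B)\Big(\mathbb E_y\operatorname{dens}(B_y)^{|\mathcal Q|}\Big)^{|\mathcal L|}\ge\operatorname{dens}(B)^{|\mathcal S|}. \tag{7}$$

Now fix $\mathbf z$. Let $\tau_j$ be the probability that
$$\big(p_{1,s_1}(z_1),\dots,p_{j,s_j}(z_j),u_{j+1},\dots,u_r\big)\in\Omega\qquad\text{for all }s_1,\dots,s_j,$$
where the $u_i$ are independent uniform points of $G\times Y$. Condition on the random choices in all coordinates except the $j$th. Then (7) and Jensen's inequality give $\tau_j\ge\tau_{j-1}^{|\mathcal S|}$. Also $\tau_0=\operatorname{dens}(\Omega)$ and $\tau_r=\mathbb P(\mathbf z\in V)$. We may therefore fix the $b_{j,s}$ and $y_{j,\lambda}$ so that
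$$\operatorname{dens}(V)\ge(\sigma^{2^R}/2)^{|\mathcal S|^r}. \tag{8}$$

**Step 4: exact identities.** Call $\zeta:V\to\mathbb F_q$ *balanced* if its sum over the intersection of $V$ with each line is zero. The scalar degenerate functions are spanned by the indicators of these intersections. By linear duality, a vector-valued map $F$ on $V$ is degenerate if and only if $\sum_{\mathbf z}\zeta(\mathbf z)F(\mathbf z)=0$ for every balanced $\zeta$.

Fix a balanced $\zeta$, and define $\Phi:\mathcal S^r\to G^*$ by
$$\Phi(s_1,\dots,s_r)=\sum_{\mathbf z\in V}\zeta(\mathbf z)\,\phi\big(b_{1,s_1}+T_{s_1}z_1,\dots,b_{r,s_r}+T_{s_r}z_r\big).$$
Every argument of $\phi$ in this sum lies in $E$. We prove two properties of $\Phi$.

**(a)** *Suppose that integers $n_s$ satisfy $\sum_s|n_s|\le M$ and $\sum_sn_sT_s=0$. Then $\sum_sn_s\Phi(\dots,s,\dots)=0$, where $s$ occupies any one position and the other labels are fixed.*

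Say that $s$ occupies position $j$. Let $\mathbf z,\mathbf z'\in V$ differ only in that coordinate. Then
$$\sum_sn_s(b_{j,s}+T_sz_j)=\sum_sn_s(b_{j,s}+T_sz_j').$$
After moving negative terms across, this relation has $\sum_s|n_s|\le M$ terms on each side. The corresponding points of $E$ lie on a single line, so $\phi$ preserves the relation. Thus the map $\mathbf z\mapsto\sum_sn_s\phi(\dots,b_{j,s}+T_sz_j,\dots)$ on $V$ is constant along lines in direction $j$. It is annihilated by $\zeta$, which proves (a).

**(b)** *For $\lambda_1,\dots,\lambda_r\in\mathcal L$, the element $a_\omega^*\Phi((\omega,\lambda_1),\dots,(\omega,\lambda_r))$ is independent of $\omega$.*

For $\mathbf z\in V$, put $(h_j,w_j)=p_{j,(\omega,\lambda_j)}(z_j)$. Then $\theta_{a_\omega}(\mathbf h,\mathbf w)=\psi(\mathbf w)$. The element
$$h_j-a_\omega w_j=b_{j,(\omega,\lambda_j)}-a_\omega y_{j,\lambda_j}$$
does not depend on $z_j$. So $\zeta$ annihilates every term of (6) with $\epsilon\ne0$, and
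$$a_\omega^*\Phi((\omega,\lambda_1),\dots,(\omega,\lambda_r))=\sum_{\mathbf z\in V}\zeta(\mathbf z)\,\psi\big(y_{1,\lambda_1}+\lambda_1(z_1),\dots,y_{r,\lambda_r}+\lambda_r(z_r)\big).$$
The right side does not involve $\omega$, which proves (b).

**Step 5: applying rigidity.** The map $\omega\mapsto T_{(\omega,\lambda)}$ has vanishing second differences on $\mathcal Q$. By (a), the map $\omega\mapsto\Phi(\dots,(\omega,\lambda),\dots)$ has degree at most $1$, in any one position. If the same $\omega$ is used in several positions, the resulting map therefore has degree at most $r$.

We prove by induction on $j=0,\dots,r$ that
$$\Phi(\underbrace{*,\dots,*}_{j},(\omega,\lambda_{j+1}),\dots,(\omega,\lambda_r))\in Z^\perp \tag{9}$$
for all $\omega\in\mathcal Q$ and $\lambda_{j+1},\dots,\lambda_r\in\mathcal L$. The case $j=0$ follows from (b) and Proposition 5(ii).

Assume (9) for $j-1$, and fix $\lambda_{j+1},\dots,\lambda_r$. For $s\in\mathcal S$, write
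$$\Psi(s;\omega)=\Phi(\underbrace{*,\dots,*}_{j-1},s,(\omega,\lambda_{j+1}),\dots,(\omega,\lambda_r))=\sum_{|I|\le r}\omega^I\Psi_I(s).$$
Each $\Psi_I$ is a fixed integer combination of the maps $\Psi(\,\cdot\,;\omega)$, so it satisfies the relations in (a).

Fix $\nu\in\mathcal Q$. Proposition 5(iii) says that $\sum_\omega\omega^IT_{(\omega,\lambda_{\nu,\omega})}=\nu^IT_*$. This relation has at most $M$ terms, with coefficients $0$ or $1$. Hence
$$\Psi(*;\nu)=\sum_{|I|\le r}\nu^I\Psi_I(*)=\sum_{|I|\le r}\sum_\omega\omega^I\Psi_I\big((\omega,\lambda_{\nu,\omega})\big)=\sum_\omega\Psi\big((\omega,\lambda_{\nu,\omega});\omega\big).$$
Every term on the right lies in $Z^\perp$ by the induction hypothesis. This proves (9).

Taking $j=r$, we get $\Phi(*,\dots,*)\in Z^\perp$ for every balanced $\zeta$. With $\mathbf b=(b_{1,*},\dots,b_{r,*})$, this says that $\phi(\mathbf b+\mathbf z)|_Z$ is degenerate on $V$. Also $\mathbf b+V\subseteq E$. Lemma 2 and (8) give
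$$\|f\|_{U^{r+1}}^2\ge\eta^2\,(\sigma^{2^R}/2)^{|\mathcal S|^r}\,(\sigma/q)^{(r+1)K_1}.$$
All the exponents are at most $2^{O(rR)}=2^{2^{O(r)}}$, so an admissible $K$ suffices. ∎

## 5. Proofs of the theorems

### 5.1. Sums of convolutions

For $\alpha$ on $A_m$ and $\beta$ on $A_{n-m}$, write $(\alpha*\beta)(x)=\sum_{ay=x}\alpha(a)\beta(y)$.

**Proposition 7.** Let $B\ge1$ and $m_0\ge0$. Suppose that $f:A_n\to\mathbb C$ satisfies
$$|f|\le B,\qquad f=\sum_i\kappa_i\,\alpha_i*\beta_i,\qquad \sum_i|\kappa_i|\le B.$$
Here $\alpha_i$ and $\beta_i$ are $1$-bounded functions on $A_{m_i}$ and $A_{n-m_i}$, with $m_i\le n/2$. Suppose that for each $i$ either $\beta_i\equiv1$ or $m_i\ge m_0$. Then for every $k\ge2$,
$$\|f\|_{U^k}\le q^2B\max\big(\|f\|_{U^2},q^{-m_0}\big)^{c_k'},$$
where $c_k'\ge2^{-2^{O(k)}}$ depends only on $k$.

*Proof.* After dividing $f$ by $B$, we may assume that $B=1$. Put $N_k=\max(\|f\|_{U^k},q^{-m_0})\le1$. We may assume that $f\ne0$.

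Apply Proposition 6 with $\delta=\|f\|_{U^{r+2}}$. We have
$$\mathbb E_{x\in A_n}(\alpha_i*\beta_i)(x)D(x)=\mathbb E_{a,y}\alpha_i(a)\beta_i(y)D(ay).$$
So (5) holds for some $i$, with $\gamma=(\delta/q)^K$. Either $q^{m_0}<(q/\gamma)^K$, or Proposition 6 gives $\|f\|_{U^{r+1}}\ge(\gamma\delta/q)^K$. In both cases $N_{r+1}\ge(\delta/q)^{K(K+1)}$. Hence
$$N_{r+2}\le qN_{r+1}^{1/(K(K+1))}.$$
Iterate this for $r=1,\dots,k-2$. The accumulated power of $q$ is at most $q^2$, since $K(K+1)\ge2$. ∎

If $W$ is a subgroup of a finite abelian group $H$, counting cubes gives
$$\|F1_{x+W}\|_{U^k(H)}=[H:W]^{-(k+1)/2^k}\|F\|_{U^k(x+W)}. \tag{10}$$
Partition $G_N$ into $G_{n_0}$ and the sets $cA_j$, with $c\in\mathbb F_q^\times$ and $n_0\le j<N$. For $F$ invariant under $\mathbb F_q^\times$, the triangle inequality and (10) give
$$\|F\|_{U^k(G_N)}\le q^{-(N-n_0)/2^k}\max_{G_{n_0}}|F|+q\sum_{n_0\le j<N}\|F\|_{U^k(A_j)}. \tag{11}$$

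### 5.2. Proof of Theorem A

Let the subscripts $\le$ and $>$ denote restriction to monic polynomials of degree at most $n/4$ and greater than $n/4$, respectively. On $A_n$, for $n\ge1$, Vaughan's identities read
$$\mu=-(\mu_\le*\mu_\le)*1+\mu_>*(\mu_>*1),$$
$$\Lambda=\mu_\le*\deg-(\mu_\le*\Lambda_\le)*1+\mu_>*(\Lambda_>*1).$$
Split each convolution according to the degrees of its two factors. In the last term of each identity, put the factor of smaller degree first. The function $\deg$ is constant on each $A_j$. By the divisor bound, both $\mu$ and $\Lambda$ satisfy the hypotheses of Proposition 7 with $B=q^{o(n)}$ and $m_0=n/4$.

By (2) and Parseval, $\|\mu\|_{U^2(A_n)}\ll_qq^{-n/10}$. Proposition 7 gives $\|\mu\|_{U^k(A_n)}\ll_{q,k}q^{-c_k'n/20}$. The bound on $G_n$ follows from (11) with $n_0=\lceil n/2\rceil$. This proves Theorem A and Corollary B. ∎

### 5.3. Proof of Theorem C

Write $\dot L_i$ for the linear part of $L_i$. Implied constants may now depend on $q$ and the $\dot L_i$. Let $C_0$ be a large integer depending on the $\dot L_i$, and put $N=n+C_0$. Then $L_i(G_n^d)\subseteq G_N$. We may assume that $n$ is large.

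**Control by Gowers norms.** We first prove the usual generalised von Neumann inequality. For $1$-bounded $f_1,\dots,f_s$ on $G_N$ and each $i$,
$$\Big|\mathbb E_{\mathbf x\in G_n^d}\prod_jf_j(L_j(\mathbf x))\Big|\ll\|f_i\|_{U^s(G_N)}. \tag{12}$$

By pairwise independence, there are $\mathbf v_1,\dots,\mathbf v_s\in\mathbb F_q[t]^d$ and $b\ne0$ such that $\dot L_i(\mathbf v_j)=b$ for all $j$, and $\dot L_j(\mathbf v_j)=0$ for $j\ne i$. Shift $\mathbf x$ by $\sum_jy_j\mathbf v_j$, with $y_j\in G_{n-C_0}$, and apply (3) in the $y_j$. The left side of (12) is at most $\max_{x\in G_N}\|f_i\|_{U^s(x+W)}$, where $W=bG_{n-C_0}$ has bounded index in $G_N$.

The function $1_{x+W}$ is an average of unimodular multiples of characters. Since $s\ge2$, it follows that $\|f_i1_{x+W}\|_{U^s(G_N)}\le\|f_i\|_{U^s(G_N)}$. Now (10) gives (12). Together with Theorem A, this proves the assertion about $\mu$.

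**Approximating $\Lambda$.** Put $w=\lfloor n/(4s)\rfloor$ and
$$\Lambda_w(x)=-\sum_{\substack{a\text{ monic},\ a\mid x\\ \deg a\le w}}\mu(a)\deg a.$$
Since $\sum_a\mu(a)u^{\deg a}=1-qu$, we have $\Lambda_w(0)=q$. So $|\Lambda_w|\le q^{o(n)}$ throughout $G_N$.

Let $n/2\le j<N$. Since $\Lambda=-(\mu\deg)*1$, estimate (2) bounds every Fourier coefficient of $\Lambda-\Lambda_w$ on $A_j$ by
$$\sum_{w<m\le j}m\,\mathbb E_{y\in A_{j-m}}\big|\mathbb E_{a\in A_m}\mu(a)\chi_\xi(ay)\big|\ll\sum_{m>w}mq^{-m/5}\ll q^{-w/6}.$$
Thus $\|\Lambda-\Lambda_w\|_{U^2(A_j)}\le q^{-w/12+o(n)}$.

As $w\le j/2$, Vaughan's identity shows that $\Lambda-\Lambda_w$ satisfies the hypotheses of Proposition 7 on $A_j$, with $B=q^{o(n)}$ and $m_0=j/4$. That proposition and (11) give
$$\|\Lambda-\Lambda_w\|_{U^s(G_N)}\ll q^{-2c_sn},$$
provided the absolute constant in the definition of $c_s$ is large enough. By (12) and telescoping, we may replace each $\Lambda$ in Theorem C by $\Lambda_w$, with total error $O(q^{-c_sn})$.

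**The main term.** For monic $a_1,\dots,a_s$, let $\varrho(\mathbf a)$ be the density of the $\mathbf x$ modulo $a_1\cdots a_s$ such that $a_i\mid L_i(\mathbf x)$ for all $i$. By the Chinese remainder theorem,
$$F(\mathbf z):=\sum_{\mathbf a}\varrho(\mathbf a)\prod_i\mu(a_i)z_i^{\deg a_i}=\prod_PF_P(\mathbf z),\qquad F_P(\mathbf z)=\mathbb E_{\mathbf x\bmod P}\prod_i\big(1-z_i^{\deg P}1_{P\mid L_i(\mathbf x)}\big).$$
Let $F_{\mathbf m}$ be the coefficient of $\mathbf z^{\mathbf m}$ in this formal power series. Since $sw\le n$, we have exactly
$$\mathbb E_{\mathbf x\in G_n^d}\prod_i\Lambda_w(L_i(\mathbf x))=(-1)^s\sum_{m_1,\dots,m_s\le w}m_1\cdots m_sF_{\mathbf m}. \tag{13}$$

Using $\prod_P(1-z^{\deg P}/|P|)=1-z$, write
$$F(\mathbf z)=\prod_i(1-z_i)\prod_PH_P(\mathbf z),\qquad H_P(\mathbf z)=\frac{F_P(\mathbf z)}{\prod_i(1-z_i^{\deg P}/|P|)}.$$
Outside a finite set of primes depending only on the $\dot L_i$, the linear parts are pairwise independent modulo $P$. For such $P$, each event $P\mid L_i(\mathbf x)$ has probability $|P|^{-1}$, and each pair of these events has probability $|P|^{-2}$. Therefore $H_P=1+O(|P|^{-3/2})$ on the polydisc $|z_i|\le q^{1/(2s)}$.

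The product converges uniformly on this polydisc, and Cauchy's estimate gives $F_{\mathbf m}\ll q^{-(m_1+\dots+m_s)/(2s)}$. Completing the sum in (13) thus costs $O(q^{-w/(3s)})$. The completed sum is
$$(-1)^s\,\partial_1\cdots\partial_sF(1,\dots,1)=\prod_PH_P(1,\dots,1)=\prod_P\beta_P.$$
This proves Theorem C. ∎

### 5.4. Proof of Theorem D

Implied constants may depend on $q$ and $r$. Suppose that $\delta=\|f\|_{U^{r+2}(A_n)}>0$. Take $D$ from Proposition 6 and put
$$\kappa=(\delta/q)^K,\qquad m_0=\lceil C_1/\kappa\rceil,$$
where $C_1$ is large in terms of $q$ and $r$. If $m_0^2>n/2$, then $\delta\ll n^{-1/(2K)}$. Suppose instead that $m_0^2\le n/2$.

Let $\mathcal P$ be the set of primes with degree in $[m_0,m_0^2]$, and let $\omega_{\mathcal P}(y)$ count those that divide $y$. Following Ramaré's identity, define on $A_n$
$$f'(x)=\sum_{\substack{Py=x\\P\in\mathcal P}}f(P)\beta(y),\qquad \beta(y)=\frac{f(y)}{1+\omega_{\mathcal P}(y)}.$$
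Then $|f'|\le1$. Moreover $f'(x)=f(x)$, unless $P^2\mid x$ for some $P\in\mathcal P$ or $x$ lies in the set $S$ of monic polynomials with no factor in $\mathcal P$.

The first exceptional set has density $O(q^{-m_0})$. For the second, sum the inequality $n1_S(x)\le\sum_{by=x}\Lambda(b)1_S(y)$ over $x\in A_n$. This gives
$$\frac{|S\cap A_n|}{q^n}\le\frac1n\sum_{\substack{y\in S\\\deg y<n}}q^{-\deg y}\le\frac1n\prod_{\substack{\deg P\le n\\P\notin\mathcal P}}(1-|P|^{-1})^{-1}\ll\frac1{m_0}.$$
For large $C_1$ it follows that $|\mathbb E f'D|\ge\kappa/2\ge1/m_0$.

Splitting by the degree of $P$, we find that (5) holds for some $m\in[m_0,m_0^2]$, with $\gamma=m_0^{-3}$. Since $m_0\ge C_1$, we also have $q^m\ge(qm_0^3)^K$ when $C_1$ is large. Proposition 6 gives $\|f\|_{U^{r+1}}\gg\delta^{K(3K+1)}$.

In both cases,
$$\|f\|_{U^{r+2}}\ll\big(\|f\|_{U^{r+1}}+1/n\big)^{1/(K(3K+1))}.$$
Iterating for $r=1,\dots,k-2$ proves Theorem D. ∎
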